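\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\ttt}{\otimes}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
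\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Drinfeld doubles and compact orbifold models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a strongly rational vertex operator algebra and $G$ any compact
Lie group of automorphisms of $V$. We determine the abelian category of
modules over the algebra of invariants $V^G$. For holomorphic $V$ it is the
category of modules over a twisted Drinfeld double of the complexification
of $G$. This extends the theorem on holomorphic orbifolds from finite groups
to all compact Lie groups.

Two of our results hold for every simple vertex operator algebra of CFT type.
Each grading-restricted $V^G$-module is the space of invariants of a unique
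equivariant twisted $V$-module. And Hilbert's theorem holds: if $V$ is
strongly finitely generated, then so is $V^G$.
\end{abstract}

\maketitle

\section*{Introduction}
The subject of this paper is the representation theory of $V^G$, where $V$
is a vertex operator algebra (VOA) and $G$ is a compact group of
automorphisms which need not be finite.

We begin with what is known for finite $G$. Call $V$ \emph{strongly rational}
if it is simple, of CFT type, self-dual, rational and $C_2$-cofinite, and
\emph{holomorphic} if in addition $V$ is its only simple module. It was
predicted in \cite{DVVV}, \cite{DPR} that for holomorphic $V$ the modules
over $V^G$ are the modules over a twisted Drinfeld double of $G$. Kirillov
\cite{K} proved this when $\Rep V^G$ is modular and the twist is trivial.
Both restrictions have since been removed. The algebra $V^G$ is strongly
rational: for solvable $G$ by \cite{Mi}, \cite{CM}, and in general by the
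recent $C_2$-cofiniteness theorem of Riesen \cite{R} combined with
\cite{Mc2}. Given this, the simple modules are described in \cite{DRX} and
the twisted double is obtained in \cite{DNR}. So the finite case is complete.

The question in \cite{K} is posed for compact groups, but the hypotheses made
there force $G$ to be finite. For infinite $G$, the general results known to
us concern the modules which occur in $V$ itself \cite{DLM1}, \cite{Mc1}.
Even strong finite generation of $V^G$ has been proved only for particular
families, such as free fields and generic affine and $\mathcal W$-algebras;
see \cite{Lin}, \cite{CL} and the survey in the introduction of \cite{R}.

Here we treat all compact Lie groups. We replace $G$ by its complexification,
a reductive group with the same invariants. The double of a reductive group
is $D(G)=G\ltimes\OO(G)$, and its modules are conjugation-equivariant sheaves
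on $G$. A twist $c$ of the double consists of a central extension of the
centralizer of each semisimple element (Section~\ref{s:double}). By
$\Rep V^G$ we mean the category of sums of grading-restricted generalized
modules; $L_0$ need not be diagonalizable.

\begin{theorem*}
Let $V$ be holomorphic and let $G$ be any reductive group of automorphisms of
$V$. Then there is a twist $c$, determined by $V$, and an equivalence of
abelian categories
$$
\Rep V^G\simeq\Rep D^c(G).
$$
In particular, simple $V^G$-modules correspond to conjugacy classes of pairs
$(s,\pi)$, where $s\in G$ is semisimple and $\pi$ is an irreducible
$c$-projective representation of the centralizer of $s$.
\end{theorem*}

Nothing is assumed about $V^G$. Theorem~\ref{t:main} gives the answer for
every strongly rational $V$, holomorphic or not. We also prove two results
for an arbitrary simple VOA of CFT type.
\begin{enumerate}
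\item If $V$ is strongly finitely generated, then so is $V^G$, and the
isotypic components of $V$ are $C_1$-cofinite (Theorem~\ref{t:hilbert}).
This extends \cite[Theorem 1.2]{R} from finite to reductive groups.
\item Every object of $\Rep V^G$ is the space of invariants of a unique
equivariant twisted $V$-module (Theorem~\ref{t:induction}).
\end{enumerate}

Our proof of (1) follows the scheme of \cite{R}: invariant clusters of fields
give differential equations, and auxiliary fields are inserted to produce
enough such clusters. The auxiliary fields of \cite{R} are built from sums
over the group, and the bound proved there is false for infinite groups
(Remark~\ref{r:riesen}). We use a determinant instead, and remove it by
sending it to infinity. The use of Weyl's polarization theorem in this
context is due to Linshaw \cite{Lin}. For (2) we apply the same determinant
inside a module, with dilations in place of translations. That a continuous
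quotient should lead to twisted equivariant sheaves on $G$ is a familiar
expectation; compare \cite{FHT}.

We do not discuss tensor products. For infinite $G$ one cannot expect fusion
to be defined on all of $\Rep V^G$: in the example of
Section~\ref{s:example}, two generic Verma modules have intertwining
operators into a continuum of simple modules. Nor do we prove that $c$ is the
transgression of a class in $H^4(BG,\Zset)$. The reader is assumed to know
the basic formalism of VOAs \cite{FHL} and classical invariant theory
\cite{PV}.

\section{Preliminaries}\label{s:prelim}
Throughout the paper $V=\bigoplus_{n\ge0}V_n$ is a simple VOA with
$V_0=\Cset\one$. We write $Y(v,z)=\sum v_{(n)}z^{-n-1}$ and
$V_+=\bigoplus_{n>0}V_n$, and we denote by $\<v\>$ the coefficient of $\one$
in $v$. The group $G$ is complex reductive, possibly disconnected. It acts
faithfully on $V$ by automorphisms, and algebraically on each $V_n$. All
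representations of algebraic groups are rational, and $E$ denotes the
projection onto $G$-invariants. We put $W=V^G$. By \cite{DLM1}, every
irreducible $G$-module occurs in $V$.

A weak $W$-module is \emph{grading-restricted} if it is a direct sum of
finite-dimensional generalized $L_0$-eigenspaces, with eigenvalues bounded
below in each coset of $\Zset$. The category $\Rep W$ consists of the weak
modules which are sums of grading-restricted submodules.

A \emph{slot} of weight $h$ is a $G$-submodule $X\subset V_h$. Let
$(X_i)_{i\in I}$ be a finite family of slots, of weights $h_i$. Put
$K_{ij}=2(h_i+h_j)$ and $e(I)=\sum_{i<j}K_{ij}-\sum_ih_i$. For
$\tau=v_1\ttt\dots\ttt v_k\in\bigotimes X_i$ set
$$
P(\tau;y)=\prod_{i<j}(y_i-y_j)^{K_{ij}}\,Y(v_1,y_1)\cdots Y(v_k,y_k)\one ,
$$
and extend linearly. By locality, $P(\tau;y)$ lies in $V[[y]]$ and does not
depend on the ordering of $I$. It is $G$-equivariant in $\tau$, and
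\begin{equation}\label{e:homog}
\sum\partial_iP=L_{-1}P,\qquad \sum y_i\partial_iP=(L_0+e(I))P .
\end{equation}
Let $I=S\sqcup S'$ and $\Theta(y_S,y_{S'})=\prod_{i\in S,\,j\in S'}
(y_i-y_j)^{K_{ij}}$. For tensors $\rho$ on $S$ and $\tau$ on $S'$,
associativity gives the following identity in $V((t))[[y]]$ (see \cite{FHL},
or \cite[Section 3]{R} for this form):
\begin{equation}\label{e:cluster}
P(\rho\ttt\tau;y_S+t,y_{S'})=
\Theta(y_S+t,y_{S'})\,Y\bigl(P(\rho;y_S),t\bigr)P(\tau;y_{S'}).
\end{equation}
If $\rho$ is invariant, the coefficients of $P(\rho;y_S)$ lie in $W$.

\begin{lemma}\label{l:dual}
Let $X$ be an irreducible slot of weight $h$, with basis $b_1,\dots,b_d$.
There is a slot $\bar X\simeq X^*$, of some weight $\bar h$, whose dual basis
$a_1,\dots,a_d$ satisfies, with $\kappa=h+\bar h$,
$$
(a_i)_{(\kappa-1)}b_j=\delta_{ij}\one,\qquad
(b_j)_{(\kappa-1)}a_i=(-1)^\kappa\delta_{ij}\one .
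$$
\end{lemma}
\begin{proof}
Since $V$ is simple, it is spanned by the vectors $a_{(n)}b_1$. So for some
$\bar h$ the invariant pairing $\<a_{(\kappa-1)}b\>$ on $V_{\bar h}\times X$
is non-zero. The resulting map $V_{\bar h}\to X^*$ is onto, and it splits.
The second formula follows by skew-symmetry.
\end{proof}

Let $\gamma=\sum b_i\ttt a_i$. The \emph{frame} of $X$ is the family
$\Sigma=\{1,\dots,d,\bar1,\dots,\bar d\}$ of $d$ copies of $X$ and $d$ copies
of $\bar X$, together with the invariant tensor
$$
\sigma=\sum_{\pi\in S_d}\sgn(\pi)\bigotimes_{i=1}^d\gamma_{\pi(i),\bar\imath}.
$$
Here the subscripts show in which slots $\gamma$ is placed.

\begin{lemma}\label{l:frame}
\begin{enumerate}
\item Let $\tau$ be a tensor on a family $I$ containing an index $0$ with
$X_0=X$. Then $\sigma\ttt\tau=\sum_{j=1}^d\gamma_{0,\bar\jmath}\ttt\tau_j$
for some tensors $\tau_j$ on the remaining slots of $\Sigma\sqcup I$.
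\item The polynomial $\<P(\sigma)\>$ is non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Antisymmetrize $\tau\ttt\bigotimes_i\gamma_{i,\bar\imath}$ over the slots
$0,1,\dots,d$. The result is zero, because $\Lambda^{d+1}X=0$. The
permutations fixing $0$ contribute $\sigma\ttt\tau$. Every other term has a
factor $\gamma_{0,\bar\jmath}$.

(2) For all $u,v\in V$ we have $\<Y(u,t)v\>=\<u\>\<v\>+O(1/t)$. So the
coefficient of $t^{\deg\Theta}$ in the vacuum component of \eqref{e:cluster}
is $\<P(\rho)\>\<P(\tau)\>$. Apply this in turn to the pairs
$S=\{i,\bar\imath\}$. We have
$\<P(b_j\ttt a_l;y_i,y_{\bar\imath})\>=\delta_{jl}(y_{\bar\imath}-y_i)^\kappa$
and
$$
\sigma=\sum_{\pi,\pi'\in S_d}\sgn(\pi\pi')\,
b_{\pi(1)}\ttt\dots\ttt b_{\pi(d)}\ttt a_{\pi'(1)}\ttt\dots\ttt a_{\pi'(d)} .
$$
Thus $\<P(\sigma)\>$ is taken to $d!\prod_i(y_{\bar\imath}-y_i)^\kappa\ne0$.
\end{proof}

\section{Untwisted sector}\label{s:untwisted}
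We first study $V$ itself as a $W$-module. Let $V^\lambda$ be its isotypic
components. Denote by $C$ the sum of $L_{-1}W$ and the span of the vectors
$w_{(-1)}v$ with $w\in W_+$, $v\in V_+$. It is graded and $G$-stable.

Let $\xi$ be a linear functional on $V$ which vanishes on $C$ and is
supported in a single weight $n>0$. Then
\begin{equation}\label{e:decay}
\xi\bigl(Y(w,t)v\bigr)=\<w\>\xi(v)+\xi(w)\<v\>+O(1/t)
\qquad(w\in W,\ v\in V).
\end{equation}

\begin{lemma}\label{l:bound}
For each family of slots $I$ there is $n_0$ such that $\xi P(\tau)=0$ for all
tensors $\tau$ on $I$ and all $\xi$ as above with $n>n_0$.
\end{lemma}
\begin{proof}
We may assume that the slots are irreducible. By \eqref{e:homog},
$\xi P(\tau)$ is a homogeneous polynomial of degree $n+e(I)$. So it is enough
to bound its degree in each variable independently of $\xi$. Fix an index
$0\in I$, add the frame $(\Sigma,\sigma)$ of $X_0$, and put
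$F=\xi P(\sigma\ttt\tau)$.

If a tensor has an invariant factor on $S$, then by \eqref{e:cluster} and
\eqref{e:decay} the corresponding polynomial is killed by
$\partial_S^{\deg\Theta+1}$, where $\partial_S=\sum_{i\in S}\partial_i$.
Taking $S=\{0,\bar\jmath\}$ and using Lemma~\ref{l:frame}(1), we see that $F$
is killed by
$$
A=\prod_{j=1}^d(\partial_0+\partial_{\bar\jmath})^p,
$$
with $p$ independent of $\xi$. Now take $S=\Sigma$ and $q=\deg\Theta$. The
coefficient of $t^q$ in \eqref{e:cluster} gives
$$
\frac1{q!}\,\partial_\Sigma^qF=
\<P(\sigma)\>\,\xi P(\tau)+\xi P(\sigma)\,\<P(\tau)\> .
$$
This is also killed by $A$. Choose $r$ so that $\partial_0^r$ kills all the
polynomials $\<P(\tau)\>$. Then $A\partial_0^r$ kills
$\<P(\sigma)\>\,\xi P(\tau)$. The first factor is a non-zero homogeneous
polynomial in $y_\Sigma$, and the second does not involve $y_\Sigma$. Taking
the part of top degree in $y_\Sigma$, we get
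$\partial_0^{dp+r}\xi P(\tau)=0$.
\end{proof}

\begin{theorem}\label{t:hilbert}
If $V$ is strongly finitely generated, then so is $V^G$, and every
$V^\lambda$ is a $C_1$-cofinite $V^G$-module.
\end{theorem}
\begin{proof}
It is enough to show that every isotypic component of $V/C$ is
finite-dimensional. For non-trivial $\lambda$ this is the definition of
$C_1$-cofiniteness. For trivial $\lambda$ it says that $W$ is
finite-dimensional modulo $L_{-1}W+(W_+)_{(-1)}W_+$, which gives strong
finite generation by induction on the weight.

Let $U\subset V_+$ be a finite-dimensional graded $G$-stable space of strong
generators. Let $F_p$ be the span of the words
$u^1_{(-n_1)}\cdots u^k_{(-n_k)}\one$ with $u^i\in U$, $n_i\ge1$ and
$\sum\wt u^i\le p$. The $(-1)$-product makes $\bigoplus F_p/F_{p-1}$ a
commutative algebra \cite{Li2}. It is an equivariant quotient of
$\cS=\Sym(U\ttt\Cset^\infty)$, where the copies of $U$ stand for its
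derivatives.

There is $r$ such that the positive-degree part $\cS^\lambda_+$ of
$\cS^\lambda$ is generated over $\cS^G$ in degrees at most $r$. For
$\Sym(U\ttt\Cset^{\dim U})$ this is Hilbert's theorem. The general case
follows by Weyl's argument: by the Cauchy formula, $\cS^\lambda$ is spanned
by the $GL_\infty$-translates of $\Sym(U\ttt\Cset^{\dim U})^\lambda$.

Let $p_0$ be $r$ times the largest weight in $U$, and let
$v\in F_p\cap V^\lambda$ with $p>p_0$. The symbol of $v$ comes from an
element of $\cS^\lambda$ all of whose terms have degree greater than $r$.
Such an element lies in $\cS_+^G\cS^\lambda_+$. Lifting the factors to $W_+$
and $V^\lambda\cap V_+$, we get $v\in C+(F_{p-1}\cap V^\lambda)$. By
induction, $V^\lambda\subset C+F_{p_0}$.

The space $F_{p_0}$ is spanned by coefficients of products
$Y(u^1,y_1)\cdots Y(u^k,y_k)\one$ with $k\le p_0$. Only finitely many
families of slots are involved. By Lemma~\ref{l:bound}, for large $n$ every
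$\xi$ vanishes on $F_{p_0}$, and hence on $V^\lambda$. So
$V_n^\lambda\subset C$ for large $n$.
\end{proof}

\begin{remark}\label{r:riesen}
For finite $G$, \cite{R} proves the analogue of Lemma~\ref{l:bound} modulo
the span of the vectors $w_{(-2)}v$. For a lattice VOA and its torus this
analogue is false, since $L_{-1}^ke^\alpha\equiv\alpha_{(-1)}^ke^\alpha$ is
non-zero modulo that span for all $k$.
\end{remark}

\section{The double $D(G)$}\label{s:double}
Let $\Rep D(G)$ be the category of $\OO(G)$-modules which are equivariant for
conjugation and on which the algebra $\OO(G)^G$ of class functions acts
locally finitely. For finite $G$ these are the modules over the usual
Drinfeld double.

The maximal ideals $\m_s$ of $\OO(G)^G$ correspond to the closed conjugacy
classes, which are the classes of semisimple elements $s$ \cite{Ri}. So every
object is a direct sum, over these classes, of modules in which each vector
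is killed by a power of $\m_s$.

Fix a semisimple $s$. Let $Z$ be its centralizer, a reductive group, and let
$\z$ be the Lie algebra of $Z$. Let $\m\subset\OO(\z)$ be the ideal generated
by the $Z$-invariant polynomials without constant term. Its zero set is the
nilpotent cone. Put $B_k=\OO(\z)/\m^k$, and call an $\OO(\z)$-module
\emph{nil} if each vector is killed by a power of $\m$.

Let $\x\in\z\ttt\OO(\z)$ be the canonical element. By the Cayley--Hamilton
theorem, it acts nilpotently on $X\ttt B_k$ for every finite-dimensional
$Z$-module $X$. Thus $se^{2\pi i\x}$ is a $B_k$-point of $G$.

\begin{lemma}\label{l:luna}
The map $(g,x)\mapsto gse^{2\pi ix}g^{-1}$ is an isomorphism
$$
G\times_Z\Spec B_k\xrightarrow{\ \sim\ }\Spec\OO(G)/\m_s^k\OO(G).
$$
\end{lemma}
\begin{proof}
Let $Z$ act on itself by conjugation and consider the map $G\times_ZZ\to G$,
$(g,l)\mapsto gslg^{-1}$. It is \'etale at $(1,1)$, because
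$\g=\z\oplus(1-\operatorname{Ad}s)\g$. It maps the closed orbit of $(1,1)$
isomorphically onto the closed class of $s$. By Luna's fundamental lemma
\cite{Lu}, it identifies the infinitesimal neighborhoods of the corresponding
fibers of the two quotient maps. Finally, the exponential and the logarithm
identify the infinitesimal neighborhoods of the nilpotent cone of $\z$ with
those of the unipotent variety of $Z$.
\end{proof}

Consequently, restriction to the closed subscheme $\{1\}\times\Spec B_k$ is
an equivalence from the $G$-equivariant $\OO(G)$-modules killed by $\m_s^k$
to the $Z$-equivariant $B_k$-modules. Its inverse is $\Ind_Z^G$. This
suggests the following definition.

\begin{definition}\label{d:double}
Let $\tZ$ be a central extension by $\Cset^\times$ of a subgroup of finite
index in $Z$. Then $\Rep D(\z,\tZ)$ is the category of $\tZ$-equivariant nil
$\OO(\z)$-modules on which $t\in\Cset^\times$ acts as $t^{-1}$.

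A \emph{twist} $c$ is a choice, for each semisimple class, of a central
extension $\tZ(s)$ of the whole centralizer of $s$. We put
$$
\Rep D^c(G)=\bigoplus_{[s]}\Rep D\bigl(\z(s),\tZ(s)\bigr).
$$
\end{definition}

If all the extensions split, then $\Rep D^c(G)\simeq\Rep D(G)$ by
Lemma~\ref{l:luna}. For finite $G$, Definition~\ref{d:double} is the usual
description of modules over a twisted double by projective representations
of centralizers \cite{DPR}.

\begin{lemma}\label{l:simple}
The simple objects of $\Rep D(\z,\tZ)$ are the irreducible $\tZ$-modules $\pi$
on which $t\in\Cset^\times$ acts as $t^{-1}$, with zero action of $\z^*$.
Moreover, $\Ext^1(\pi,\pi')=\Hom_{\tZ}(\z^*\ttt\pi,\pi')$.
\end{lemma}
\begin{proof}
A simple object $H$ is finitely generated over $\OO(\z)$. Its support is a
non-empty closed invariant subset of the nilpotent cone, so it contains $0$.
Hence $\z^*H\ne H$, and so $\z^*H=0$. An extension of $\pi$ by $\pi'$ splits
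over $\tZ$, and the action of $\z^*$ on it is an arbitrary equivariant map
$\z^*\ttt\pi\to\pi'$.
\end{proof}

\section{Twisted modules}\label{s:twisted}
When $G$ is infinite, twisted modules come in families. We therefore do not
fix the twisting automorphism in advance.

Let $\K$ be the algebra spanned by the monomials $z^\mu(\log z)^j$, where
$\mu\in\Cset$ and $j\ge0$. For a vector space $M$ put
$M\{z\}=M[[z]]\ttt_{\Cset[z]}\K$, and define $M\{z_1,z_2\}$ similarly. We use
two elementary facts.
\begin{itemize}
\item The Taylor expansion $z_1=z_2+y$ is an injective map
$M\{z_1,z_2\}\to M\{z_2\}[[y]]$. Indeed, it preserves total degree, and the
part of a given total degree is a finite sum of monomials.
\item Multiplication by $z_1-z_2$ is invertible on $(M\{z_1\})\{z_2\}$.
\end{itemize}

A \emph{field} is a linear map $M\to M\{z\}$. Two fields are \emph{local} if
$(z_1-z_2)^K[a(z_1),b(z_2)]=0$ for some $K$. In this case
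$(z_1-z_2)^Ka(z_1)b(z_2)m$ lies in $M\{z_1,z_2\}$, and we define fields
$a_{(n)}b$ by
$$
(z_1-z_2)^Ka(z_1)b(z_2)m\big|_{z_1=z_2+y}
=y^K\sum_n(a_{(n)}b)(z_2)\,m\,y^{-n-1}.
$$
As usual (Dong's lemma), $a_{(n)}b$ is local with every field which is local
with $a$ and $b$; see \cite{B}.

\begin{definition}\label{d:twisted}
A \emph{twisted module} is a space $M$ with pairwise local fields $Y(v,z)$,
linear in $v\in V$, such that
\begin{enumerate}
\item $Y(\one,z)=\id$ and $Y(u_{(n)}v)=Y(u)_{(n)}Y(v)$ for all $u,v,n$;
\item $Y(w,z)m\in M((z))$ for all $w\in W$, $m\in M$.
\end{enumerate}
It is \emph{$g$-twisted} if $Y(v,e^{2\pi i}z)=Y(gv,z)$. It is
\emph{equivariant} if $G$ acts on it and $gY(v,z)g^{-1}=Y(gv,z)$ for all
$g\in G$. The category of equivariant twisted modules is denoted by $\T^G$.
\end{definition}

The definition of a $g$-twisted module is Bakalov's \cite{B}. For $g$ of
finite order it is equivalent to the usual notion of a weak twisted module,
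up to the convention $g\leftrightarrow g^{-1}$. The next lemma uses only
condition (1).

\begin{lemma}\label{l:span}
\begin{enumerate}
\item For a subspace $N\subset M$, the coefficients of the series $Y(v,z)n$,
$v\in V$, $n\in N$, span a submodule.
\item If $b_i$ is a basis of an irreducible slot and $\sum_iY(b_i,z)m_i=0$,
then all $m_i$ are zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Modulo the span, $(z_1-z_2)^KY(u,z_1)Y(v,z_2)n$ has zero Taylor expansion
along the diagonal. So it is zero, and we may cancel $(z_1-z_2)^K$.

(2) By Lemma~\ref{l:dual},
$m_j=\sum_i\bigl(Y(a_j)_{(\kappa-1)}Y(b_i)\bigr)(z)\,m_i=0$.
\end{proof}

We now show that the monodromy of a twisted module is always a point of $G$,
with coordinates in $\End M$. If $gv=\sum_\alpha f_\alpha(g)v_\alpha$ with
$f_\alpha\in\OO(G)$, write $\mathbf gv=\sum_\alpha v_\alpha\ttt f_\alpha$.

\begin{theorem}\label{t:monodromy}
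A twisted module $M$ has a unique $\OO(G)$-module structure which commutes
with the fields and satisfies
\begin{equation}\label{e:monodromy}
Y(v,e^{2\pi i}z)=Y(\mathbf gv,z):=\sum_\alpha Y(v_\alpha,z)f_\alpha .
\end{equation}
Morphisms of twisted modules are $\OO(G)$-linear. If $M$ is equivariant, this
structure makes it an object of $\Rep D(G)$.
\end{theorem}
\begin{proof}
Put $\tY(v,z)=Y(v,e^{2\pi i}z)$. These fields form another twisted module
structure on $M$. They are local with all $Y(u,z)$, and $\tY=Y$ on $W$.

Take an irreducible slot $X$ with $b_i,a_i$ as in Lemma~\ref{l:dual}. Let
$v_i$ be the images of the $b_i$ under any $G$-map $X\to V$. The series
$\sum_iY(v_i,y)a_i$ has coefficients in $W$. By the two facts above,
$$
\sum_i\tY(v_i,z)\tY(a_i,x)=\sum_iY(v_i,z)Y(a_i,x).
$$
Multiply on the right by $\tY(b_j,x')$ and take the $(\kappa-1)$-th product
in the variables $x,x'$. This gives
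\begin{equation}\label{e:cij}
\tY(v_j,z)=\sum_iY(v_i,z)\,c_{ij}(x'),\qquad
c_{ij}=Y(a_i)_{(\kappa-1)}\tY(b_j).
\end{equation}
The left side does not depend on $x'$. Taking $v_i=b_i$ and using
Lemma~\ref{l:span}(2), we see that the fields $c_{ij}$ are constant. A
constant field which is local with $Y(u,z)$ commutes with it.

Choose one slot $X$ in each isomorphism class of irreducible $G$-modules, and
let $f_{ij}$ be its matrix coefficients, $gb_j=\sum_if_{ij}(g)b_i$. All these
functions together form a basis of $\OO(G)$. Define a linear map $c$ by
$c(f_{ij})=c_{ij}$. Then \eqref{e:cij} is \eqref{e:monodromy}.

Let $b'_l$ be a basis of a second such slot, with matrix coefficients
$f'_{kl}$. We can compute $\tY\bigl((b_j)_{(n)}b'_l\bigr)$ either from
\eqref{e:monodromy} or as a product of two fields. Comparing the answers for
all $n$ gives
$$
\sum_{i,k}Y(b_i,z_1)Y(b'_k,z_2)
\bigl(c(f_{ij})c(f'_{kl})-c(f_{ij}f'_{kl})\bigr)=0 .
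$$
By Lemma~\ref{l:span}(2), applied twice, $c$ is multiplicative. The same
lemma gives uniqueness, linearity of morphisms, and equivariance of $c$ under
conjugation.

It remains to check local finiteness. Let $m\in M$. The series $Y(b_j,z)m$
involve finitely many exponents modulo $\Zset$ and finitely many powers of
$\log z$. So they are killed by some non-zero polynomial $p$ in the
monodromy. By Lemma~\ref{l:span}(2), the entries of the matrix
$p\bigl((f_{ij})\bigr)$ kill $m$. Hence the character of $X$ takes finitely
many values on the zero set of the annihilator of $m$. By the
Nullstellensatz, a non-zero polynomial in this character kills $m$. Since
characters span $\OO(G)^G$, we are done.
\end{proof}

\begin{theorem}\label{t:ff}
The functor $M\mapsto M^G$, from $\T^G$ to weak $W$-modules, is exact and
fully faithful. Its essential image is closed under direct sums, submodules
and quotients.
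\end{theorem}
\begin{proof}
The functor is exact and commutes with direct sums because $G$ is reductive.

We claim that $M$ is generated by $M^G$. Let $m_i$ be the images of the $b_i$
under a $G$-map from an irreducible slot to $M$. Such vectors span $M$. The
series $\sum_iY(a_i,x)m_i$ has coefficients in $M^G$, and
$$
\sum_i\bigl(Y(b_j)_{(\kappa-1)}Y(a_i)\bigr)(x)\,m_i=(-1)^\kappa m_j .
$$
This proves the claim. So the functor is faithful, and $M^G=0$ implies $M=0$.

Let $N\subset M^G$ be a $W$-submodule. By Lemma~\ref{l:span}(1), the
invariants of the submodule generated by $N$ are spanned by the coefficients
of $Y(Ev,z)n$. So they equal $N$. This gives closure under submodules and
quotients.

Finally, let $f\colon M_1^G\to M_2^G$ be a $W$-morphism. The submodule of
$M_1\oplus M_2$ generated by the graph of $f$ has this graph as its
invariants. So it projects isomorphically onto $M_1$, and it is the graph of
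a morphism extending $f$.
\end{proof}

\section{Twisted sectors}\label{s:sectors}
Our next goal is the following theorem. It needs no finiteness assumption on
$V$ or on $V^G$.

\begin{theorem}\label{t:induction}
Every object of $\Rep V^G$ is isomorphic to $M^G$ for some $M\in\T^G$, which
is unique up to isomorphism.
\end{theorem}

By Theorem~\ref{t:ff}, it is enough to construct $M$ for a module
$N=\bigoplus_{\ell\ge0}N_\ell$, where $N_\ell$ is the finite-dimensional
generalized eigenspace of $L_0$ with eigenvalue $h_0+\ell$. Let $N'$ be the
graded dual. We first find the correlation functions of $M$ as formal series.
Then we show that they are elementary functions, and finally we recover $M$
from them.

For a family of slots $I$, let $\widehat\OO_I=\Cset[[z_i-1:i\in I]]$. Put
$\vartheta_i=z_i\,\partial/\partial z_i$ and
$\vartheta_S=\sum_{i\in S}\vartheta_i$. Taylor expansion embeds
$\K^{\ttt I}$ in $\widehat\OO_I$. The image consists of the series which, for
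each $i$, are killed by a non-zero polynomial in $\vartheta_i$.

For homogeneous $w\in W$ write $Y_N(w,t)=\sum_lt^{l-\wt w}o_l(w)$, so that
$o_l(w)$ raises degree by $l$. Extend $o_l$ linearly and put
$$
\Pi_l(\tau)=o_l\bigl(EP(\tau;z-1)\bigr),\qquad \Pi(\tau)=\sum_l\Pi_l(\tau).
$$
The matrix coefficients $\<n',\Pi(\tau)n\>$ lie in $\widehat\OO_I$. Since
$o_l((L_{-1}+L_0)w)=l\,o_l(w)$, formulas \eqref{e:homog} give
\begin{equation}\label{e:euler}
\begin{gathered}
\vartheta_I\Pi_l(\tau)=(l+e(I))\,\Pi_l(\tau),\\
Y_N\bigl(EP(\tau;t(z-1)),t\bigr)=\sum_lt^{l+e(I)}\,\Pi_l(\tau).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:dilation}
Let $I=S\sqcup S'$. Let $\rho$ be an invariant tensor on $S$, let $\tau$ be a
tensor on $S'$, and let $n\in N_\ell$, $n'\in N'$. Define
$R_r\in\widehat\OO_I$ by
$$
\sum_{r\ge e(S)-\ell}R_rt^r=\Theta(tz_S,z_{S'})\sum_{l\ge-\ell}t^{l+e(S)}
\<n',\Pi(\tau)\Pi_l(\rho)n\> .
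$$
Then only finitely many $R_r$ are non-zero, $\vartheta_SR_r=rR_r$, and
$$
\sum_rR_r=\<n',\Pi(\rho\ttt\tau)n\> .
$$
\end{lemma}
\begin{proof}
Replacing $\tau$ by $E\tau$, we may assume that $\tau$ is invariant. The
formula $\vartheta_SR_r=rR_r$ follows from \eqref{e:euler}.

For $w,w'\in W$, the three series
$$
\<n',Y_N(w',1)Y_N(w,t)n\>,\quad
\<n',Y_N(w,t)Y_N(w',1)n\>,\quad
\<n',Y_N(Y(w,t-1)w',1)n\>
$$
are the expansions at $t=0,\infty,1$ of one element of
$\Cset[t^{\pm1},(t-1)^{-1}]$. Apply this coefficientwise to
$w=P(\rho;t(z_S-1))$ and $w'=P(\tau;z_{S'}-1)$, and multiply by
$\Theta(tz_S,z_{S'})$. We get an element $R$ of
$\Cset[t^{\pm1},(t-1)^{-1}][[z-1]]$.

By \eqref{e:euler}, the expansion of $R$ at $t=0$ is $\sum R_rt^r$. If
$n'\in N'_{\ell'}$, its expansion at $\infty$ has degree at most
$\ell'+e(S)+\deg\Theta$. By \eqref{e:cluster}, its expansion at $t=1$ is
$$
\bigl\<n',Y_N\bigl(P(\rho\ttt\tau;tz_S-1,z_{S'}-1),1\bigr)n\bigr\>,
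$$
which has no pole. So $R$ is a Laurent polynomial in $t$, and its value at
$t=1$ is as stated.
\end{proof}

The next result is the key step.

\begin{theorem}\label{t:elementary}
All the series $\<n',\Pi(\tau)n\>$ lie in $\K^{\ttt I}$. Moreover, for each
irreducible slot $X$ and each $\ell$ there is a finitely generated
$\Cset[z]$-submodule $\K_{X,\ell}\subset\K$ with the following property. If
$I$ is any family containing an index $0$ with $X_0=X$, and $n\in N_\ell$,
then
$$
\<n',\Pi(\tau)n\>\in\K_{X,\ell}\ttt\K^{\ttt(I\setminus0)}
\qquad\text{for all $\tau$ and $n'$.}
$$
\end{theorem}
\begin{proof}
We may assume that all slots are irreducible. Fix $0\in I$ and let
$(\Sigma,\sigma)$ be the frame of $X=X_0$. Put
$$
\phi=\<n',\Pi(\tau)\,\cdot\,\>\in N_\ell^*\ttt\widehat\OO_I,\qquad
\Gamma=\Pi_0(\sigma)|_{N_\ell}\in\End(N_\ell)\ttt\widehat\OO_\Sigma .
$$
Note that $\Gamma$ depends only on $X$ and $\ell$. By \eqref{e:homog}, the
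homogeneous part of $P(\sigma)$ of degree $e(\Sigma)$ is $\<P(\sigma)\>\one$,
and this is non-zero by Lemma~\ref{l:frame}(2). So there is a linear
functional $\epsilon$ on $\widehat\OO_\Sigma$, a multiple of a Taylor
coefficient, such that $\epsilon(\Gamma)=\id$.

Call a series in $\widehat\OO_{\Sigma\sqcup I}$ \emph{$r_0$-admissible} if it
is killed by
$$
A_J=\prod_{j=1}^d\prod_{r\in J}(\vartheta_0+\vartheta_{\bar\jmath}-r)
$$
for some finite set $J$ of integers $r\ge r_0$. Such series form a vector
space which is stable under all $\vartheta_i$. If a Laurent monomial
$z^\alpha$ has $\alpha_0+\alpha_{\bar\jmath}\ge-q$ for all $j$, then
multiplication by it takes $r_0$-admissible series to $(r_0-q)$-admissible
ones.

Let $n\in N_\ell$. Apply Lemma~\ref{l:frame}(1) and then
Lemma~\ref{l:dilation} with $S=\{0,\bar\jmath\}$, for which
$e(S)=\kappa\ge0$. We see that $\<n',\Pi(\sigma\ttt\tau)n\>$ is
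$(-\ell)$-admissible.

Now apply Lemma~\ref{l:dilation} with $S=\Sigma$. The series $R_r$ are the
$\vartheta_\Sigma$-eigencomponents of $\<n',\Pi(\sigma\ttt\tau)n\>$, so they
are $(-\ell)$-admissible too. The series $\phi\Gamma n$ is the coefficient of
$t^{e(\Sigma)}$ in
$$
\Bigl(\sum_{r\ge e(\Sigma)-\ell}R_rt^r\Bigr)
\prod_{i\in\Sigma,\,j\in I}z_j^{-K_{ij}}(1-tz_i/z_j)^{-K_{ij}} .
$$
Only the terms of order at most $\ell$ in $t$ of the product contribute. In
them the variables $z_\Sigma$ have non-negative exponents, and $z_0$ has
exponent at least $-\ell-\sum_{i\in\Sigma}K_{i0}$. Hence
\begin{equation}\label{e:AJ}
A_J(\phi\Gamma)=0\quad\text{for a finite set }J\subset\Zset_{\ge r_1},
\qquad r_1=-2\ell-\sum_{i\in\Sigma}K_{i0}.
\end{equation}
The number $r_1$ depends only on $X$ and $\ell$.

The operator $A_J$ is monic in $\vartheta_0$. Applying $\epsilon$ to
\eqref{e:AJ} gives an equation
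$$
\vartheta_0^p\phi+\sum_{k<p}(\vartheta_0^k\phi)\,Q_k=0,
\qquad Q_k\in\End(N_\ell).
$$
As $N_\ell$ is finite-dimensional, a non-zero polynomial in $\vartheta_0$
kills $\phi$. Any index of $I$ can play the role of $0$, so the first
assertion follows.

In particular, the first assertion applies to the entries of $\Gamma$. So
there is a non-zero polynomial $f$, depending only on $X$ and $\ell$, with
$f(-\vartheta_{\bar\jmath})\Gamma=0$ for all $j$. The difference
$f(\vartheta_0-r)-f(-\vartheta_{\bar\jmath})$ is divisible by
$\vartheta_0+\vartheta_{\bar\jmath}-r$. Therefore \eqref{e:AJ} implies that
$\prod_{r\in J}f(\vartheta_0-r)^d$ kills $\phi\Gamma$. Applying $\epsilon$,
we see that it kills $\phi$. The roots of this polynomial have the form
$\mu+r$ with $f(\mu)=0$ and $r\ge r_1$, and their multiplicities are at most
$d\deg f$. So we can take for $\K_{X,\ell}$ the module generated by
$z^{\mu+r_1}(\log z)^j$ with $f(\mu)=0$ and $j<d\deg f$.
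\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:induction}]
Let $\mathcal R_k=\K^{\ttt k}[(z_i-z_j)^{-1}]$. A \emph{correlation system}
$m$ is a collection of multilinear maps
$$
(n';v_1,\dots,v_k)\longmapsto m(n';v_1,\dots,v_k)\in\mathcal R_k,
\qquad k\ge0,\ n'\in N',\ v_i\in V,
$$
with the following properties for homogeneous arguments.
\begin{enumerate}
\item[(a)] It is symmetric under simultaneous permutations of the $v_i$ and
the $z_i$, and an argument equal to $\one$ can be omitted.
\item[(b)] The \emph{numerator}
$\prod_{i<j}(z_i-z_j)^{K_{ij}}m(n';v_1,\dots,v_k)$ lies in $\K^{\ttt k}$.
\item[(c)] The Laurent expansion of $m(n';v_1,\dots,v_k,u,v)$ at
$z_{k+1}=z_{k+2}+y$ is $m(n';v_1,\dots,v_k,Y(u,y)v)$.
\item[(d)] For each $u$ there is a finitely generated $\Cset[z]$-submodule
$\K_u\subset\K$ such that the numerators of all $m(n';v_1,\dots,v_k,u)$ lie
in $\K^{\ttt k}\ttt\K_u$.
\end{enumerate}
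Let $\mathcal M$ be the space of correlation systems. Define $Y(u,z)m$ by
putting $z_{k+1}=z$ in $m(n';v_1,\dots,v_k,u)$ and expanding the factors
$(z_i-z)^{-K}$ in non-negative powers of $z$.

Each coefficient of this series inherits (a), (b) and (c). It also inherits
(d). Indeed, by (d) for $u$, a fixed coefficient involves the expansions of
the factors $(z_i-z)^{-K}$ only up to an order which does not depend on the
other arguments. So for any $u'$ the module $\K_{u'}$ is at worst multiplied
by a fixed negative power of the variable. By (d) again,
$Y(u,z)m\in\mathcal M\{z\}$.

The series $Y(u,z_1)Y(v,z_2)m$ and $Y(v,z_2)Y(u,z_1)m$ are two expansions of
the same functions $m(n';v_1,\dots,v_k,u,v)$. So (a) and (b) give locality,
and (a) and (c) give Definition~\ref{d:twisted}(1). The group $G$ acts on
$\mathcal M$ through the arguments $v_i$, and $gY(u,z)g^{-1}=Y(gu,z)$.

For $n\in N$ put
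$$
\iota(n)(n';v_1,\dots,v_k)=\prod_{i<j}(z_i-z_j)^{-K_{ij}}\,
\<n',\Pi(v_1\ttt\dots\ttt v_k)n\> .
$$
Properties (b) and (d) are Theorem~\ref{t:elementary}. Properties (a) and (c)
can be checked on Taylor series, where they follow from locality and
associativity for $P$. So $\iota(n)\in\mathcal M$. It is $G$-invariant, and
the case $k=0$ shows that $\iota$ is injective.

Let $w\in W$ be homogeneous. Then $\Pi_l(w)=z^{l-\wt w}o_l(w)$. Apply
Lemma~\ref{l:dilation} with $S$ consisting of the single slot $\Cset w$. It
shows that the numerator of $\iota(n)(n';v_1,\dots,v_k,w)$ is
$\Theta\cdot\<n',\Pi(v_1\ttt\dots\ttt v_k)Y_N(w,z)n\>$. This means that
\begin{equation}\label{e:iota}
Y(w,z)\iota(n)=\iota\bigl(Y_N(w,z)n\bigr).
\end{equation}

Let $M\subset\mathcal M$ be spanned by the coefficients of the series
$Y(v,z)\iota(n)$. It is stable under the fields by Lemma~\ref{l:span}(1), and
$G$ acts on it rationally. By \eqref{e:iota}, $M^G=\iota(N)\simeq N$.
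Finally, for $w\in W$ the series
$$
(z_1-z_2)^KY(w,z_1)Y(v,z_2)\iota(n)=(z_1-z_2)^KY(v,z_2)Y(w,z_1)\iota(n)
$$
contains only integral powers of $z_1$ and no $\log z_1$. Cancelling
$(z_1-z_2)^K$ gives Definition~\ref{d:twisted}(2). Thus $M\in\T^G$.
\end{proof}

\section{The rational case}\label{s:rational}
From now on $V$ is strongly rational. We use three known results.
\begin{enumerate}
\item[(i)] If $G_0$ is a finite cyclic group of automorphisms, then every
weak $V^{G_0}$-module is a direct sum of simple ordinary modules, and there
are finitely many of the latter \cite{CM}.
\item[(ii)] If $V$ is holomorphic and $g$ has finite order, there is exactly
one simple $g$-twisted module \cite{DLM2}.
\item[(iii)] Every derivation of $V$ has the form $a_{(0)}$ with $a\in V_1$.
This was proved recently by Han \cite{H1}, \cite{H2}.
\end{enumerate}
By (iii) and complete reducibility, there is a $G$-equivariant embedding
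$\g\subset V_1$ such that $x\in\g$ acts on $V$ as $x_{(0)}$. This is our only
use of (iii).

Let $F$ be a twisted module which is equivariant for a closed subgroup
$Z\subset G$. The space $\Ind_Z^GF$ of regular maps $\varphi\colon G\to F$
with $\varphi(gl)=l^{-1}\varphi(g)$, $l\in Z$, is an object of $\T^G$ with
fields
\begin{equation}\label{e:ind}
\bigl(Y(v,z)\varphi\bigr)(g)=Y(g^{-1}v,z)\varphi(g).
\end{equation}
Its invariants are $F^Z$.

\begin{lemma}\label{l:finiteorder}
Let $g$ have finite order. Every $g$-twisted module is a direct sum of simple
ones. There are finitely many simple $g$-twisted modules, and they are
ordinary.
\end{lemma}
\begin{proof}
This is known, but it follows quickly from Theorem~\ref{t:ff} for the group
$G_0$ generated by $g$. Let $F$ be $g$-twisted. The invariants of
$\Ind_1^{G_0}F$ are $F$. By (i), the induced module is therefore a direct sum
of simple equivariant modules taken from a finite list. By Clifford's
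argument, each of these is a finite direct sum of simple twisted modules. Now
$F$ is a direct summand of the induced module. If $F$ is simple, the induced
module has finite length, so $F$ has finite length over $V^{G_0}$.
\end{proof}

Next we recall Li's operator \cite{Li1}, with coefficients in a commutative
algebra $B$. Let $a\in\g\ttt B$ be the sum of a semisimple element of $\g$
and a commuting element which acts nilpotently on each $V_n\ttt B$. The
operators $a_{(n)}$, $n\ge0$, commute. Put
$$
\Delta(a,z)=\exp\Lambda(z),\qquad
\Lambda(z)=\sum_{n\ge0}\frac{\partial_z^n\log z}{n!}\,a_{(n)} .
$$
For each $v\in V$ we have $\Delta(a,z)v\in V\ttt B\ttt\K$. The commutator
formula gives $[\Lambda(z),Y(u,y)]=Y(\Lambda(z+y)u,y)$, and hence
$$
\Delta(a,z)Y(u,y)=Y(\Delta(a,z+y)u,y)\Delta(a,z).
$$
Suppose that $Y$ is a $B$-linear twisted module structure whose monodromy
$g\in G(B)$ fixes $a$. By the last formula,
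\begin{equation}\label{e:delta}
Y^a(v,z)=Y(\Delta(a,z)v,z)
\end{equation}
is a twisted module structure with monodromy $ge^{2\pi ia}$. Replacing $a$ by
$-a$ inverts this operation.

Let $s\in G$ be semisimple, with centralizer $Z$, and let $M$ be a simple
$s$-twisted module. Define
$$
\tZ(s,M)=\{(g,\psi)\in Z\times GL(M)\mid
\psi Y(v,z)\psi^{-1}=Y(gv,z)\text{ for all }v\in V\}.
$$

\begin{lemma}\label{l:extension}
There are finitely many simple $s$-twisted modules, and exactly one if $V$ is
holomorphic. The group $\tZ(s,M)$ is algebraic and acts rationally on $M$. It
is a central extension by $\Cset^\times$ of a subgroup of finite index in
$Z$, namely the stabilizer of the class of $M$.
\end{lemma}
\begin{proof}
The Zariski closure of the group generated by $s$ is the product of a finite
group and a torus, and it is central in $Z$. So
\begin{equation}\label{e:s0}
s=s_0e^{2\pi ih},
\end{equation}
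where $s_0$ is central in $Z$ and of finite order, and $h\in\z$ is semisimple
and fixed by $Z$. The operation \eqref{e:delta} with $a=h$ identifies
$s_0$-twisted and $s$-twisted modules, compatibly with $Z$. The first
assertion now follows from Lemma~\ref{l:finiteorder} and (ii). For the rest
we may replace $M$ by the corresponding ordinary $s_0$-twisted module.

By Schur's lemma, the kernel of $\tZ(s,M)\to Z$ is $\Cset^\times$. The image
contains the identity component of $Z$, because for $x\in\z$ the zero mode of
$x$ on $M$ preserves the weight spaces and can be exponentiated.

Let $T$ be a non-zero weight space of $M$. By Lemma~\ref{l:span}(1), $M$ is
spanned by the coefficients of $Y(v,z)t$, $t\in T$. A pair
$(g,\psi_0)\in Z\times GL(T)$ comes from $\tZ(s,M)$ exactly when the rule
$Y(v,z)t\mapsto Y(gv,z)\psi_0t$ respects all linear relations among these
coefficients. This is a closed condition, so $\tZ(s,M)$ is a closed subgroup
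of $Z\times GL(T)$. Its action on $M$ is rational, because $M$ is a sum of
quotients of $V\ttt T$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{t:main}
Let $V$ be strongly rational and let $G$ be a reductive group of
automorphisms of $V$. There is an equivalence of abelian categories
$$
\bigoplus_{(s,M)}\Rep D\bigl(\z(s),\tZ(s,M)\bigr)
\xrightarrow{\ \sim\ }\Rep V^G .
$$
The sum is over the $G$-orbits of pairs consisting of a semisimple element
$s$ and the class of a simple $s$-twisted module $M$. An object $H$ of the
summand $(s,M)$ is sent to
$$
(M\ttt H)^{\tZ(s,M)},\qquad\text{with}\quad
Y(w,z)=Y_M(\Delta(\x,z)w,z).
$$
\end{theorem}
\begin{proof}
We first identify $\T^G$ with the direct sum in the statement. By
Theorem~\ref{t:monodromy}, $\T^G$ is a direct sum of subcategories, one for
each semisimple class, in which every vector is killed by a power of $\m_s$.
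Fix $s$. Let $\T_s$ be the category of $Z$-equivariant twisted modules $F$
with an equivariant nil action of $\OO(\z)$ which commutes with the fields,
and with monodromy $se^{2\pi i\x}$.

The summand of $\T^G$ belonging to $s$ is equivalent to $\T_s$. It suffices
to check this for modules killed by $\m_s^k$, and then to pass to unions. The
fields are $\OO(G)$-linear, so they act on the restriction of such a module
to the slice of Lemma~\ref{l:luna}. The restriction is then an object of
$\T_s$. In the other direction we use \eqref{e:ind}. The monodromy of
\eqref{e:ind} at the point $g$ is $gse^{2\pi i\x}g^{-1}$, so it agrees with
the $\OO(G)$-action given by Lemma~\ref{l:luna}. By that lemma the two
functors are inverse on underlying equivariant modules, and the natural
isomorphisms commute with the fields. The $G$-invariants of $\Ind_Z^GF$ are
$F^Z$.

Write $s$ as in \eqref{e:s0} and put $a=h+\x$. This element is $Z$-invariant
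and is fixed by $se^{2\pi i\x}=s_0e^{2\pi ia}$. So \eqref{e:delta} identifies
$\T_s$ with the category of $Z$-equivariant $s_0$-twisted modules with a
commuting equivariant nil action of $\OO(\z)$. By
Lemma~\ref{l:finiteorder}, such a module has the form
$$
\bigoplus_{M_0}M_0\ttt H_{M_0},
$$
where $M_0$ runs over the simple $s_0$-twisted modules and $H_{M_0}$ is the
multiplicity space. The group $Z$ permutes the summands.

Let $M$ be the $s$-twisted module obtained from $M_0$ using $h$. Giving the
part of the module which belongs to the orbit of $M_0$ is the same as giving
$H=H_{M_0}$ as an object of $\Rep D(\z,\tZ(s,M))$. The $Z$-invariants of this
part are $(M_0\ttt H)^{\tZ(s,M)}$. Since
$\Delta(a,z)=\Delta(h,z)\Delta(\x,z)$, the action of $W$ on them is the one
in the statement.

By Theorems~\ref{t:ff} and \ref{t:induction}, the functor in the statement is
therefore fully faithful, and its essential image contains $\Rep W$. It
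remains to show that $N=(M_0\ttt H)^{\tZ(s,M)}$ lies in $\Rep W$. We may
assume that $H$ is finitely generated over some $B_k$. Then every irreducible
$\tZ(s,M)$-module has finite multiplicity in $H$, by Hilbert's theorem. So
the weight grading of $M_0$ gives a grading $N=\bigoplus_\mu N(\mu)$ which is
bounded below and has finite-dimensional pieces.

For homogeneous $w\in W$ we have $a_{(0)}w=0$, so
$\Delta(a,z)w=\sum_jz^{-j}w^j$ with $w^j$ of weight $\wt w-j$. Thus $w_{(n)}$
maps $N(\mu)$ to $N(\mu+\wt w-n-1)$. It follows that the operator equal to
$L_0-\mu$ on $N(\mu)$ is a locally finite endomorphism of the $W$-module $N$.
Its generalized eigenspaces are grading-restricted modules, and $N$ is their
direct sum.
\end{proof}

If $V$ is holomorphic, there is one $M$ for each $s$, and $\tZ(s,M)$ is an
extension of the whole centralizer. These extensions form a twist $c$. This
proves the theorem of the introduction. Lemma~\ref{l:simple} gives the
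following consequence for every strongly rational $V$.

\begin{corollary}\label{c:simple}
\begin{enumerate}
\item The simple objects of $\Rep V^G$ are the multiplicity spaces
$N(s,M,\pi)=(M\ttt\pi)^{\tZ(s,M)}$, with $\pi$ as in Lemma~\ref{l:simple}.
They are all non-zero, and two of them are isomorphic exactly when the
triples are conjugate under $G$.
\item There are no extensions between modules belonging to different orbits
of pairs $(s,M)$, and
$$
\Ext^1\bigl(N(s,M,\pi),N(s,M,\pi')\bigr)=
\Hom_{\tZ(s,M)}\bigl(\z(s)^*\ttt\pi,\pi'\bigr).
$$
\item $\Rep V^G$ is semisimple if and only if $G$ is finite.
\end{enumerate}
\end{corollary}

\section{Example: central charge one}\label{s:example}
Let $V$ be the lattice VOA of $\sqrt2\,\Zset$ and let $G=PGL_2$. Then $V^G$
is the Virasoro VOA $L(1,0)$, and the two simple $V$-modules together
decompose as
$$
\bigoplus_{j\in\frac12\Zset_{\ge0}}\Cset^{2j+1}\ttt L(1,j^2)
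$$
under $SL_2\times L(1,0)$; see \cite{DG}.

Take $s=1$. The two simple $V$-modules give the two summands of
Theorem~\ref{t:main} on which the center of $SL_2$ acts by $+1$ and by $-1$.
So the part of $\Rep L(1,0)$ which contains the degenerate modules $L(1,j^2)$
is equivalent to the category of $SL_2$-equivariant quasi-coherent sheaves on
$\mathfrak{sl}_2$ supported on the nilpotent cone. The module $L(1,j^2)$
corresponds to $\Cset^{2j+1}$ placed at the origin. By
Corollary~\ref{c:simple}, the space $\Ext^1(L(1,j^2),L(1,k^2))$ is
one-dimensional if $|j-k|=1$ or $j=k\ne0$, and is zero otherwise.

For $s\ne1$, the simple $s$-twisted modules are sums of Fock modules, and the
stabilizer of each is a maximal torus. The corresponding summands consist of
modules over $\Cset[x]$ with $x$ locally nilpotent, graded by the characters
of the torus. These are the simple Verma modules and their logarithmic
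self-extensions.

\end{document}
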